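\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,scale={0.72,0.76}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SZ}{\mathscr Z}
\newcommand{\SG}{\mathscr G}
\newcommand{\td}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}

\title[Gaussian bounds and Harnack inequality for the critical SHF]{Gaussian bounds, volume doubling and the Harnack inequality for the critical two-dimensional Stochastic Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical two-dimensional Stochastic Heat Flow is a singular random measure whose logarithm is log--log-correlated. We prove that it nevertheless satisfies the basic estimates of uniformly parabolic theory. Almost surely, at all points of a compact space-time region and at all small scales, its kernel is comparable to the heat kernel times the product of its two marginals. Moreover, its solutions are locally doubling measures, and their ratios satisfy the scale-invariant parabolic Harnack inequality. The constants are deterministic. The result is borderline: the constant in the kernel bounds does not tend to $1$ at small scales. We also prove the kernel bounds for the mollified stochastic heat equation, uniformly up to criticality.
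\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
The critical two-dimensional Stochastic Heat Flow (SHF), constructed in \cite{CSZ23} and characterized in \cite{Tsa24}, plays the role of the fundamental solution of the planar heat equation with a space-time white noise potential. For a classical parabolic equation, the local behavior of positive solutions is governed by Moser's Harnack inequality \cite{Mos64} and Aronson's Gaussian bounds \cite{Aro67}. It is not clear that anything similar should survive for the SHF. The equation is scaling critical, so it is not covered by the pathwise theories of singular SPDEs, and its solutions are measures singular with respect to Lebesgue measure \cite{CSZ25}.

Much is now known about the mass of a small ball. Its logarithm satisfies a central limit theorem \cite{GT26}, and its moments of fixed positive or negative order have been estimated sharply \cite{LX26}. The sets carrying most of the mass are studied in \cite{GN26}. The renormalized logarithm of the SHF was constructed in \cite{KPZ26} and has a $\log\log$ covariance. For the directed polymer of length $N$ in the critical window, the maximum of the log-partition function is asymptotic to $2\sqrt{2\log N}$ \cite{CNZ26}.

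These results describe how irregular the SHF is. The present paper shows that, up to bounded factors, all of this irregularity is carried by one weight at each end of the kernel, and that these weights are doubling. Factorizations of this type are known for polymers in weak disorder as local limit theorems at \emph{prescribed} endpoints; see \cite{Sin95,Gab23}. Our statements hold at criticality, with no exceptional points or times, and at every small scale. To our knowledge no such scale-invariant estimates were available for the SHF.

\subsection{Motivations from cooling Gaussian fields}
Xie \cite{Xie26} introduced Gaussian fields in which the scale $e^{-k}$ contributes a variance of order $k^{-2\alpha}$, $\alpha\in(0,1/2]$, and proved tightness of their recentered maxima. The case $\alpha=1/2$ was proposed there as a model for the extremal landscape of the SHF.

The local geometry of such a landscape depends on a different extreme value, namely the largest contribution of a \emph{single} scale. There are $e^{2k}$ boxes of side $e^{-k}$ in the unit square, so this contribution is of order $k^{1/2-\alpha}$. It diverges for every $\alpha<1/2$. At $\alpha=1/2$ it neither diverges nor vanishes. Heuristically, then, the SHF sits exactly at the threshold where neighboring balls can have uniformly comparable masses.

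A Gaussian approximation does not justify this heuristic. A change of order one at scale $e^{-k}$ is a large deviation, governed by moments of order $\pm ck$. This is the largest order at which one can hope for good bounds, since the binding energy of $n$ replicas grows exponentially in $n$; see \cite{GQT21,LW26,FS26}. We need such moments for \emph{ratios} of partition functions, uniformly as both endpoints shrink to points.

\subsection{Main Results}
Let $g_t(x):=(2\pi t)^{-1}e^{-|x|^2/2t}$. Fix a smooth even probability density $j$ supported in $B(0,1/2)\subset\R^2$, and put $j_\eps:=\eps^{-2}j(\cdot/\eps)$. With $W$ a cylindrical Wiener process on $L^2(\R^2)$, consider the It\^o equation
\begin{equation}\label{eq:she}
\td u_t=\tfrac12\Delta u_t\,\td t+\beta u_t\,(j_\eps*\td W_t).
\end{equation}
Let $Z_{s,t}(x,y)$ be its fundamental solution from $(s,x)$ to $(t,y)$, identified with the measure $Z_{s,t}(x,y)\,\td x\,\td y$. The \emph{critical length} of \eqref{eq:she} is
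\[
\ell_c:=\eps\,e^{2\pi/\beta^2}.
\]

Let $\mathcal C$ be the metrizable space of continuous maps from $\{(s,t)\colon s\le t\}$ to the Radon measures on $\R^2\times\R^2$, with locally uniform vague convergence. We use the following result \cite[Proposition 1.5]{Tsa24}. For each $\vartheta\in\R$ there is an explicit choice $\beta=\beta_\eps(\vartheta)$, along which $\ell_c$ has a limit in $(0,\infty)$, such that $Z$ converges in law in $\mathcal C$ as $\eps\to0$. The limit $\SZ=\SZ^\vartheta$ is the SHF. It has mean $g_{t-s}(x-y)\,\td x\,\td y$, is independent over disjoint time intervals, and satisfies $\SZ_{s,s}=\delta_x(\td y)\,\td x$. No other result on the SHF enters the proofs.

\subsubsection{The Stochastic Heat Flow}
Since $\SZ$ is singular, it can only be compared with the heat kernel after inserting singular weights. We use its own marginals, and set
\begin{equation}\label{eq:G}
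\SG_{s,t}(\td x,\td y):=g_{t-s}(x-y)\,\SZ_{s,t}(\td x,\R^2)\,\SZ_{s,t}(\R^2,\td y).
\end{equation}

\begin{theorem}[Gaussian bounds]\label{thm:gauss}
For every $\delta>0$ there is a deterministic constant $C$, independent of $\vartheta$, with the following property. Almost surely, for every $N\ge1$ there is $r_*>0$ such that, for all $-N\le s<t\le N$ with $t-s\le r_*^2$,
\begin{equation}\label{eq:gauss}
\frac1C\Bigl(1+\frac{|x-y|}{\sqrt{t-s}}\Bigr)^{-\delta}\SG_{s,t}\ \le\ \SZ_{s,t}\ \le\ C\Bigl(1+\frac{|x-y|}{\sqrt{t-s}}\Bigr)^{\delta}\SG_{s,t}
\end{equation}
as measures on $\{(x,y)\colon |x|\wedge|y|\le N\}$.
\end{theorem}

In contrast with Aronson's bounds, the same Gaussian appears on both sides of \eqref{eq:gauss}.

Call $\varphi$ an \emph{initial datum} if it is a bounded, continuous, nonnegative function on $\R^2$ that is not identically zero. The corresponding solution is the measure $u_t^\varphi(\td y):=\int\varphi(x)\SZ_{0,t}(\td x,\td y)$.

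\begin{theorem}[Doubling and Harnack inequality]\label{thm:harnack}
There is a deterministic constant $C$, independent of $\vartheta$, such that almost surely the following holds. For every initial datum $\varphi$ and compact $K\subset(0,\infty)\times\R^2$ there is $r_0>0$ such that, for all $(t,y)\in K$ and $r\le r_0$:
\begin{enumerate}
\item $0<u^\varphi_t(B(y,2r))\le C\,u^\varphi_t(B(y,r))<\infty$.
\item For every initial datum $\varphi'$, the density $w(s,\cdot)=\td u_s^{\varphi'}/\td u_s^\varphi$ exists, is jointly continuous on $(0,\infty)\times\R^2$, and satisfies
\[
\sup_{[t-4r^2,\,t-3r^2]\times B(y,r)}w\ \le\ C\inf_{[t-r^2,\,t]\times B(y,r)}w .
\]
\end{enumerate}
\end{theorem}

Note that $r_0$ does not depend on $\varphi'$. Together with \cite{CSZ25}, part (1) shows that the SHF is a singular, locally doubling measure.

The other half of the threshold heuristic is also correct: the factorization does not become uniformly exact at small scales.

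\begin{theorem}[Sharpness]\label{thm:sharp}
There is a deterministic $\kappa>0$ such that, almost surely, for every small enough $\rho=2^{-n}$ there is $s\in[0,1)$ for which the inequality $\SZ_{s,s+\rho^2}\ge(1-\kappa)\SG_{s,s+\rho^2}$ between measures on $B(0,\rho/\kappa)\times B(0,\rho)$ is false.
\end{theorem}

\subsubsection{The mollified equation}
Behind these results is an estimate for \eqref{eq:she} in which $\beta$ and $\eps$ enter only through $\ell_c$.

\begin{theorem}\label{thm:she}
For all $\delta,M>0$ there is $C=C(\delta,M,j)$ such that the following holds whenever $\ell_c\ge1$, $N\ge1$ and $r\le1$. With probability at least $1-CN^3(r/\ell_c)^M$, the bounds \eqref{eq:gauss}, with $Z$ in place of $\SZ$ there and in \eqref{eq:G}, hold for all $|x|\wedge|y|\le N$ and all $-N\le s<t\le N$ with $\eps^2\le t-s\le r^2$.
\end{theorem}

In the subcritical and quasi-critical regimes $\ell_c\to\infty$, and one may take $r=1$.

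\subsection{Main ideas for the proofs}
At scale $\rho$ the effective coupling is $1/k$, where $k=\log(\ell_c/\rho)$. A union bound over space-time cells therefore needs failure probabilities $e^{-Mk}$ with $M>4$. We obtain them by bounding one random variable per cell in $L^p$, with $p=ck$, by a constant that does not depend on $k$.

\subsubsection{Stability up to moments of order $k$}
For $p\le ck$, solutions of either sign stay within $C\sqrt{p/k}$ of the heat flow in a negative Sobolev norm (Proposition~\ref{prop:stab}). The proof uses no moment formula. We apply It\^o's formula to a logarithmic energy built from the two-body scattering solution, in which the two divergent terms cancel exactly. Controlling an overlap by It\^o's formula for a Green function is an old idea \cite{BEP91,CH06}; see also \cite{Nak25} for the martingale structure of the SHF.

\subsubsection{Scale decomposition: a random walk on scales}
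We follow the scale at which a positive solution is spread out. Along suitable stopping times it performs a strongly biased random walk, and the mass changes by at most a factor $2$ per step. This gives moments of order $\pm ck$ with an arbitrarily small polynomial loss. The classical Appell transformation reduces point-like targets to the total mass.

\subsubsection{Contraction of determinants}
The dependence of the normalized kernel on its starting point is measured by a $2\times2$ determinant. Any two solutions have a linear combination of mass zero, which the heat flow contracts. Repeating this at each scale gains almost a full power of the distance between the starting points. This beats the polynomial loss, and chaining concludes. Loss of memory of the initial condition, at fixed times and by other methods, also plays a role in \cite{GT26,KPZ26}.

\subsection{Discussion on the constants}
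We do not identify the best constants in Theorems~\ref{thm:gauss} and~\ref{thm:harnack}. We expect them to solve variational problems for the heat equation with a deterministic potential ranging over a ball of $L^2(\R\times\R^2)$, and so to differ from those of a $\log\log$-correlated Gaussian chaos.

\subsection{Outline of the paper}
Section~\ref{sec:she} treats the mollified equation. Section~\ref{sec:shf} passes to the limit and proves Theorems~\ref{thm:gauss}--\ref{thm:sharp}. The stability estimate is proved in Appendix~\ref{app}.

\section{Proof for Theorem \ref{thm:she}}\label{sec:she}

We write $\ip{f,f'}:=\int ff'$, $P_tf:=g_t*f$ and $\|f\|_{H^s}:=\|(1-\Delta)^{s/2}f\|_{L^2}$. The norm of $L^p(\PP)$ is $\|\cdot\|_p$. A function in an argument of $Z_{s,t}$ means integration against it.

We use some standard facts for fixed $\eps>0$, which follow from the Feynman--Kac formula and Kolmogorov's criterion. The ratio $Z_{s,t}(x,y)/g_{t-s}(x-y)$ is positive and continuous, with at most polynomial growth in $(x,y)$ locally uniformly in $s<t$. The Chapman--Kolmogorov identity holds. The law of $Z$ is invariant under translations and under the time reversal $(s,x,t,y)\mapsto(1-t,y,1-s,x)$.

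We say that the equation is \emph{$k$-weak} if
\begin{equation}\label{eq:weak}
2\pi/\beta^2\ \ge\ k+\log_+(1/\eps).
\end{equation}
In particular, $\beta^2\le2\pi/k$. Set $\tau:=1/32$ and
\[
\mathcal P:=\{z=(s,x,t,y)\colon 0\le s\le t-\tau,\ t\le1\},\qquad \ip z:=1+|x|+|y|.
\]
Let $d(z,z')$ be the maximum of $|s-s'|^{1/2}$, $|t-t'|^{1/2}$, $|x-x'|$ and $|y-y'|$. Define
\[
U_t(y):=Z_{0,t}(1,y),\quad U_s^*(x):=Z_{s,1}(x,1),\quad
\Lambda(z):=\log\frac{Z_{s,t}(x,y)}{g_{t-s}(x-y)U_s^*(x)U_t(y)} .
\]
Most of this section is devoted to the following estimate at unit scale.

\begin{proposition}\label{prop:unit}
Let $\delta\in(0,1/11]$ and $M>0$. There are $A,k_0$ such that, if \eqref{eq:she} is $k$-weak with $k\ge k_0$, the following hold with probability at least $1-e^{-Mk}$.
\begin{enumerate}
\item[(a)] $|\Lambda(z)|\le A+9\delta\log\ip z$ for all $z\in\mathcal P$.
\item[(b)] $|\Lambda(z)-\Lambda(z')|\le A\ip z^2d(z,z')^{1/2}$ for all $z,z'\in\mathcal P$ with $d(z,z')\le1$.
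\item[(c)] For all $t\in[0,1]$ and $y\in\Z^2$, both $P_{2-t}U_t(y)$ and $P_{2-t}U^*_{1-t}(y)$ lie between $A^{-1}(1+|y|)^{-\delta}$ and $A(1+|y|)^\delta$.
\end{enumerate}
\end{proposition}

\subsection{Auxiliary equations}
It is convenient to let the mollification scale grow with time. For $\zeta\ge0$ consider
\begin{equation}\label{eq:aux}
\td u_t=\tfrac12\Delta u_t\,\td t+\beta u_t\,(j_{\eps(1+\zeta t)}*\td W_t),\qquad t\ge0,
\end{equation}
again called $k$-weak if \eqref{eq:weak} holds. Initial conditions may have either sign, and satisfy $e^{v\cdot x}u_0\in L^2$ for all $v\in\R^2$. The solution is then continuous in each of these weighted norms, and their suprema over bounded time intervals have moments of all orders.

The family \eqref{eq:aux} has three symmetries, none of which changes $\beta$. In each case the new function solves \eqref{eq:aux} with a new noise.
\begin{enumerate}
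\item[(S1)] \emph{Scaling.} If $\sigma$ is a stopping time and $\ell>0$, then conditionally on $\mathcal F_\sigma$ the function $\ell^2u_{\sigma+\ell^2t}(\ell x)$ is a solution with parameters $\eps(1+\zeta\sigma)/\ell$ and $\zeta\ell^2/(1+\zeta\sigma)$.
\item[(S2)] \emph{Shear.} For $v\in\R^2$, the function $e^{v\cdot x+|v|^2t/2}u_t(x+vt)$ is a solution with the same parameters.
\item[(S3)] \emph{Appell transformation.} Let $\zeta=0$, $T>0$ and $h_t:=g_{T-t}(\cdot-y)$. There is a solution $w$ with parameters $\eps$ and $1/T$ such that
\[
w_0=u_0h_0,\qquad \ip{u_t,h_t}=\ip{w_{Tt/(T-t)},1}\quad\text{for }0\le t<T .
\]
\end{enumerate}
The first two are immediate. For (S3), take $y=0$. The product $uh$ solves \eqref{eq:she} with the additional drift $\nabla\cdot(x\,uh)/(T-t)$. Put $\sigma:=Tt/(T-t)$ and $\lambda:=1+\sigma/T$, so that $\td\sigma=\lambda^2\td t$. The substitution $w_\sigma(x):=\lambda^{-2}(u_th_t)(x/\lambda)$ removes the drift and turns the mollification scale into $\lambda\eps$. This also applies to $u_0\equiv1$.

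\begin{proposition}\label{prop:stab}
For every $\bar\zeta$ there are $c,C>0$ such that, if \eqref{eq:aux} is $k$-weak, $\zeta\le\bar\zeta$, $16\le p\le ck$ and $u_0$ is deterministic, then
\[
\Bigl\|\sup_{t\le1}\bigl(\|u_t-P_tu_0\|_{H^{-1/4}}+|\ip{u_t-u_0,1}|\bigr)\Bigr\|_p\le C\sqrt{p/k}\,\|u_0\|_{H^{-1/4}} .
\]
\end{proposition}

The proof is in Appendix~\ref{app}. To use this at scale $\ell$, set $|w|_\ell:=\|\ell^2w(\ell\,\cdot)\|_{H^{-1/4}}$. By the Fourier transform, for $L\ge1$,
\begin{equation}\label{eq:norms}
\begin{gathered}
L^{3/4}|w|_\ell\le|w|_{L\ell}\le L|w|_\ell,\qquad |P_tw|_\ell\le|w|_\ell,\\
|P_{\ell^2}w|_\ell\le\tfrac12\ip{w,1}\quad\text{if }w\ge0 .
\end{gathered}
\end{equation}

We run \eqref{eq:aux} up to a horizon $H$, and always assume that
\begin{equation}\label{eq:horizon}
\text{either }\ \zeta=0\text{ and }H=1,\qquad\text{or }\ \zeta\in[1/2,64]\text{ and }H\ge1 .
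\end{equation}
In both cases $1+\zeta\sigma\ge(1\vee\sigma)/2$ for $\sigma\le H$.

Fix $L\ge8$. A \emph{step} starts at a stopping time $\sigma\le H$ from a scale $\ell\le1\vee\sqrt\sigma$, and lasts for a time $(L\ell)^2$. After rescaling by $L\ell$ in (S1), the mollification scale is at least $\eps/(2L)$ and the slope is at most $128L^2$. The rescaled equation is thus $k/2$-weak for large $k$. Write $w:=u_\sigma$ and $\tilde u_t:=u_{\sigma+t}-P_tw$. Conditionally on $\mathcal F_\sigma$, Proposition~\ref{prop:stab} gives
\begin{equation}\label{eq:step}
\Bigl\|\sup_{t\le(L\ell)^2}\bigl(|\tilde u_t|_{L\ell}+|\ip{\tilde u_t,1}|\bigr)\Bigr\|_p\le C_L\sqrt{p/k}\,|w|_\ell,\qquad 16\le p\le c_Lk .
\end{equation}

In the next four lemmas, $\delta\in(0,1)$ is arbitrary, $c$ and $C$ depend only on $\delta$ and $j$, the equation is $k$-weak with $k\ge C$, and $1\le p\le ck$. In their proofs, $L$ is chosen large depending on $\delta$, and a fixed multiple of $\delta$ is as good as $\delta$.

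\subsection{Positive and negative moments}
We say that $w\ge0$ is \emph{spread at scale $\ell$} if $|w|_\ell\le2\ip{w,1}$.

\begin{lemma}\label{lem:walk}
If $u_0\ge0$ has mass $1$ and is spread at scale $\ell_0\le1$, then
\[
\Bigl\|\sup_{t\le H}\ip{u_t,1}^{\pm1}\Bigr\|_p\le C(\sqrt H/\ell_0)^\delta .
\]
\end{lemma}

\begin{proof}
Consider a step for which $w=u_\sigma$ has mass $m$ and is spread at scale $\ell$. We interrupt it as soon as $|\tilde u_t|_{L\ell}+|\ip{\tilde u_t,1}|$ reaches $m/2$, and then call it a failure. Otherwise it is a success. By Markov's inequality and \eqref{eq:step}, with an exponent equal to a small multiple of $k$, the conditional probability of failure is at most $q:=e^{-c'k}$, where $c'=c'(L)>0$. The mass stays in $[m/2,2m]$ during the step. Let $w'$ be the solution at its end.

After a success, \eqref{eq:norms} gives $|w'|_{L\ell}\le m/2+m/2$, so $w'$ is spread at scale $L\ell$. After a failure, $|w'|_\ell\le2m+m/2$. Hence $|w'|_{\ell/L}\le\frac52L^{-3/4}m\le m$, and $w'$ is spread at scale $\ell/L$. We start the next step from the new scale. The condition $\ell\le1\vee\sqrt\sigma$ is preserved, and we continue until time $H$ is reached.

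Let $S$ and $F$ count successes and failures, and let $n\ge1$ be minimal with $L^n\ell_0\ge\sqrt H$. Time $H$ is reached at the latest when $S-F=n$, so $S\le n+F$ throughout. Along the steps, $2^{-S}(2q)^{-F}$ is a supermartingale. Therefore the final count satisfies $\E(4q)^{-F}\le2^n$, and in particular it is finite. If $4^p\le1/(4q)$, then
\[
\E\sup_{t\le H}\ip{u_t,1}^{\pm p}\le\E\,2^{p(S+F)}\le2^{pn}\,\E\,4^{pF}\le4^{pn}.
\]
It remains to choose $L$ with $L^\delta\ge4$.
\end{proof}

A \emph{source} $\phi=(s,x,a)$ stands for the function $g_a(\cdot-x)$ placed at time $s$. A \emph{target} $\psi=(t,y,b)$ stands for $g_b(\cdot-y)$ at time $t$. They form an \emph{$\eta$-pair} if $(s,x,t,y)\in\mathcal P$ and $a,b\in[\eta^2,1]$. Write
\[
Z(\phi,\psi):=Z_{s,t}(\phi,\psi),\qquad Z(\phi,\one):=Z_{s,1}(\phi,1),\qquad Z(\one,\psi):=Z_{0,t}(1,\psi).
\]
With $g(\phi,\psi):=g_{t-s+a+b}(x-y)$, the smoothed version of $\Lambda$ is
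\[
\Lambda(\phi,\psi):=\log\frac{Z(\phi,\psi)}{g(\phi,\psi)Z(\phi,\one)Z(\one,\psi)} .
\]

\begin{lemma}\label{lem:crude}
For an $\eta$-pair, the variables $Z(\phi,\psi)/g(\phi,\psi)$, $Z(\phi,\one)$, $Z(\one,\psi)$, their reciprocals, and $e^{|\Lambda(\phi,\psi)|}$ have $L^p$ norm at most $C\eta^{-\delta}$. Moreover, for every $y$,
\[
\Bigl\|\sup_{t\le1}\bigl(P_{2-t}U_t(y)\bigr)^{\pm1}\Bigr\|_p\le C,
\]
and likewise with $U^*_{1-t}$ in place of $U_t$.
\end{lemma}

\begin{proof}
Apply (S3) from time $s$ with $T=t-s+b\in[\tau,2]$. Then $Z(\phi,\psi)$ is the mass of $w$ at a time at most $H=2\eta^{-2}$. The initial condition $w_0$ is $g(\phi,\psi)$ times a Gaussian density of variance $aT/(a+T)\ge\eta^2/2$, so it is spread at scale $\eta/2$. Lemma~\ref{lem:walk} gives the first bound.

The same lemma with $\zeta=0$ handles $Z(\phi,\one)$. Time reversal handles $Z(\one,\psi)$, and H\"older's inequality handles $e^{|\Lambda|}$. For the last claim use (S3) with $u_0\equiv1$ and $T=2$, so that $w_0=g_2(\cdot-y)$ and $H=2$.
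\end{proof}

\subsection{Contraction}
Let $\Theta(x):=\cosh x_1\cosh x_2$ and $[w]_\ell:=|\Theta(\cdot/\ell)w|_\ell$. Multiplication by a bounded Lipschitz function is bounded on $H^{-1/4}$. Hence $|w|_\ell\le C[w]_\ell$ and $[w]_{L\ell}\le CL[w]_\ell$, and $[w]_1$ is equivalent to $\sum_{v\in\{\pm1\}^2}|e^{v\cdot x}w|_1$. Applying Proposition~\ref{prop:stab} to the four sheared solutions in (S2), we get for any step
\begin{equation}\label{eq:wstep}
\sup_{t\le(L\ell)^2}\bigl\|[\tilde u_t]_{L\ell}\bigr\|_p\le C_L\sqrt{p/k}\,[w]_\ell,\qquad 16\le p\le c_Lk .
\end{equation}

For the heat flow we have, with an absolute constant $C_0$,
\begin{equation}\label{eq:heat}
|\ip{w,1}|\le C_0[w]_\ell,\qquad \bigl[P_{(L\ell)^2}w-\ip{w,1}g_{(L\ell)^2}\bigr]_{L\ell}\le C_0L^{-1}[w]_\ell .
\end{equation}
To see this, take $\ell=1$ and use $|\ip{w,f}|\le[w]_1\|f/\Theta\|_{H^1}$. The choice $f=1$ gives the first bound. The second quantity is at most the $L^2(\td x)$ norm of $\Theta(x)\ip{w,f_x}$, where $f_x(y):=g_1(x-y/L)-g_1(x)$. Now
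\[
\int\Theta(x)^2\bigl(|f_x(y)|^2+|\nabla f_x(y)|^2\bigr)\td x\le CL^{-2}(1+|y|^2)\Theta(y/L)^2,
\]
and integration against $\Theta(y)^{-2}\td y$ proves \eqref{eq:heat}.

Combine \eqref{eq:step}, \eqref{eq:wstep} and \eqref{eq:heat}, taking $p/k$ small in terms of $L$. Conditionally on $\mathcal F_\sigma$, with a constant $C_1\ge1$ \emph{independent of $L$}, we obtain
\begin{equation}\label{eq:contract}
\begin{aligned}
\bigl\|[u_{\sigma+(L\ell)^2}]_{L\ell}\bigr\|_p+\Bigl\|\sup_{t\le(L\ell)^2}|\ip{u_{\sigma+t},1}|\Bigr\|_p&\le C_1[w]_\ell,\\
\bigl\|[u_{\sigma+(L\ell)^2}]_{L\ell}\bigr\|_p&\le C_1L^{-1}[w]_\ell\quad\text{if }\ip{w,1}=0 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:signed}
For $u_0$ of either sign, $\ell_0\le1$ and $t\le H$, we have $\|\ip{u_t,1}\|_p\le C(\sqrt H/\ell_0)^\delta[u_0]_{\ell_0}$.
\end{lemma}

\begin{proof}
Iterate the first line of \eqref{eq:contract} along the scales $L^i\ell_0$, with $L^\delta\ge C_1$.
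\end{proof}

\begin{lemma}\label{lem:det}
Let $(\phi,\psi)$ and $(\phi',\psi)$ be $\eta$-pairs with $a,a'\le4\eta^2$, $|s-s'|\le4\eta^2$ and $|x-x'|\le4\eta$. Then
\[
\|\Lambda(\phi,\psi)-\Lambda(\phi',\psi)\|_p\le C\eta^{1-\delta}(1+|x-y|).
\]
The same bound holds for the analogous change of target.
\end{lemma}

\begin{proof}
By time reversal it suffices to change the source. We may assume $s'\le s$ and $x=0$. Put $D:=1+|y|$, $\ell_*:=\tau/(4D)$ and $\ell_i:=L^{i+1}\eta$. If $\ell_0>\ell_*$, then $\eta D$ is bounded below and Lemma~\ref{lem:crude} suffices. Otherwise let $n$ be maximal with $\ell_n\le\ell_*$. Set $\sigma_i:=s+\ell_1^2+\dots+\ell_i^2$, so that $\sigma_n\le s+\tau/2$. We estimate
\[
\mathcal D:=Z(\phi,\psi)Z(\phi',\one)-Z(\phi',\psi)Z(\phi,\one).
\]

\medskip\noindent\textbf{Step 1: Elimination.}
We construct $\mathcal F_{\sigma_i}$-measurable functions $f_i,f_i'$ such that
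\begin{equation}\label{eq:det}
\mathcal D=Z_{\sigma_i,t}(f_i,\psi)Z_{\sigma_i,1}(f_i',1)-Z_{\sigma_i,t}(f_i',\psi)Z_{\sigma_i,1}(f_i,1).
\end{equation}
Start with $f_0:=g_a$ and $f_0':=Z_{s',s}(\phi',\cdot)$. By \eqref{eq:wstep}, $\|[f_0]_{\ell_0}[f_0']_{\ell_0}\|_p\le C$.

Given $f_i,f_i'$, we first arrange that one of them has mass zero. Suppose neither does, and suppose by symmetry that $|\ip{f_i',1}|\,[f_i]_{\ell_i}\le|\ip{f_i,1}|\,[f_i']_{\ell_i}$. Replace $f_i'$ by
\[
f_i'-\frac{\ip{f_i',1}}{\ip{f_i,1}}f_i .
\]
This preserves \eqref{eq:det} and at most doubles $[f_i']_{\ell_i}$. Then evolve both functions to time $\sigma_{i+1}$ to get $f_{i+1},f'_{i+1}$. The conditional Cauchy--Schwarz inequality and \eqref{eq:contract}, with exponent $2p$, give
\begin{equation}\label{eq:gain}
\bigl\|[f_n]_{\ell_n}[f_n']_{\ell_n}\bigr\|_p\le C(2C_1^2/L)^n\le C(\eta D)^{1-\delta},
\end{equation}
provided $L^\delta\ge2C_1^2$.

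\medskip\noindent\textbf{Step 2: The remaining time.}
Condition on $\mathcal F_{\sigma_n}$, and let $f\in\{f_n,f_n'\}$. Put $T:=t-\sigma_n+b\in[\tau/2,2]$ and $h:=g_T(\cdot-y)$. Then
\[
h(\ell_n\xi)=h(0)\,e^{v\cdot\xi-\ell_n^2|\xi|^2/2T},\qquad v:=\ell_ny/T,\quad|v|\le1/2 .
\]
The function $\Theta(\xi/2)h(\ell_n\xi)/(h(0)\Theta(\xi))$ is therefore bounded and Lipschitz, uniformly in the parameters. Hence $[fh]_{2\ell_n}\le Ch(0)[f]_{\ell_n}$. Also $h(0)\le Cg(\phi,\psi)$, because $T\le t-s+a+b\le3$. By (S3) and Lemma~\ref{lem:signed},
\[
\|Z_{\sigma_n,t}(f,\psi)\|_{2p}\le C\eta^{-2\delta}g(\phi,\psi)[f]_{\ell_n},\qquad
\|Z_{\sigma_n,1}(f,1)\|_{2p}\le C\eta^{-\delta}[f]_{\ell_n}.
\]
With \eqref{eq:det} and \eqref{eq:gain}, this yields $\|\mathcal D\|_p\le C\eta^{1-4\delta}D\,g(\phi,\psi)$.

Write $\mathcal D=X-Y$, where $X,Y>0$ are the two products in its definition. Then
\[
|\Lambda(\phi,\psi)-\Lambda(\phi',\psi)|\le|\mathcal D|\Bigl(\frac1X+\frac1Y\Bigr)+\Bigl|\log\frac{g(\phi',\psi)}{g(\phi,\psi)}\Bigr| .
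\]
The last term is at most $C\eta D$, since $\eta D\le1$. H\"older's inequality and the negative moments in Lemma~\ref{lem:crude} finish the proof.
\end{proof}

\subsection{Chaining}

\begin{proof}[Proof of Proposition \ref{prop:unit}]
For $n\ge0$, let $\mathcal P_n$ consist of the points of $\mathcal P$ with $s,t\in4^{-n}\Z$ and $x,y\in2^{-n}\Z^2$. Put $\Lambda_n(z):=\Lambda((s,x,4^{-n}),(t,y,4^{-n}))$. Let $\Xi$ be the supremum of all the variables
\begin{gather*}
2^{-2\delta n}\ip z^{-\delta}e^{|\Lambda_n(z)|},\qquad 2^{n/2}\ip z^{-2}|\Lambda_n(z)-\Lambda_{n'}(z')|,\\
(1+|y|)^{-\delta}\sup_{t\le1}\bigl(P_{2-t}U_t(y)\bigr)^{\pm1},\qquad(1+|y|)^{-\delta}\sup_{t\le1}\bigl(P_{2-t}U^*_{1-t}(y)\bigr)^{\pm1}.
\end{gather*}
In the first line, $z\in\mathcal P_n$, $n'\in\{n,(n-1)_+\}$, $z'\in\mathcal P_{n'}$ and $d(z,z')\le2^{1-n}$. In the second, $y\in\Z^2$.

We can pass from $z$ to $z'$ inside $\mathcal P$ by changing the source and the target one at a time, since at least one of $t-s'$ and $t'-s$ is at least $\tau$. By Lemmas~\ref{lem:crude} and~\ref{lem:det}, the variables in the first line have $L^p$ norm at most $C2^{-\delta n}\ip z^{-\delta}$. Those in the second have norm at most $C(1+|y|)^{-\delta}$.

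There are at most $C2^{8n+4m}$ points $z\in\mathcal P_n$ with $\ip z\le2^m$. Take $p=ck$, with $k_0$ so large that $\delta p\ge9$. Summing $p$-th powers gives $\|\Xi\|_p\le C$. Thus
\[
\PP(\Xi>A_0)\le e^{-Mk},\qquad A_0:=Ce^{M/c}.
\]

Suppose $\Xi\le A_0$. Then (c) holds. For $z\in\mathcal P$, define $z_n\in\mathcal P_n$ by rounding $s$ down, $t$ up, and $x,y$ to nearest grid points. We have $d(z_n,z_{n-1})\le2^{1-n}$ and $\Lambda_n(z_n)\to\Lambda(z)$. Hence
\[
|\Lambda(z)-\Lambda_n(z_n)|\le CA_02^{-n/2}\ip z^2 .
\]
Choose $n$ with $\ip z^4\le2^n<2\ip z^4$. Then this error is bounded and $e^{|\Lambda_n(z_n)|}\le CA_0\ip z^{9\delta}$, which gives (a).

For (b), it is enough to treat $d(z,z')\le1/2$. Choose $n$ with $2^{-n-2}<d(z,z')\le2^{-n-1}$. Then $d(z_n,z_n')\le2^{1-n}$, and (b) follows from the triangle inequality.
\end{proof}

\subsection{Regular cells}
We now put the conclusions in a form that makes sense for measures. Given constants $\delta$, $C_*$ and $R\ge5$, let $B:=B(0,5R)$. For a family $Z\in\mathcal C$ write $U_t(\td y):=Z_{0,t}(\R^2,\td y)$. We call $Z$ \emph{regular} if the following hold.
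\begin{enumerate}
\item[(R1)] $Z_{s,t}(B(x,1)\times B(y,1))\le C_*\ip ze^{-|x-y|^2/4}$ for all $z\in\mathcal P$.
\item[(R2)] For $0\le s\le t-\tau$ and $t\le1$, the bounds \eqref{eq:gauss} hold for $Z$, with constant $C_*$, on $\{|x|\wedge|y|<1\}$.
\item[(R3)] $U_t(\overline B(0,R))\ge1/C_*$ for $t\in[\tau,1]$.
\item[(R4)] For every $s\le0$ and nonnegative $\varphi\in C_c(\R^2)$ there is a continuous $f\ge0$ on $[\tau,1)\times B$ such that $Z_{s,t}(\varphi,\td y)=f(t,y)U_t(\td y)$ on $B$, and
\[
\|f\|_{C^{1/2}([\tau,t_1]\times B)}\le e^{C_*/(t_2-t_1)}\inf_Bf(t_2,\cdot),\qquad\tau\le t_1<t_2<1 .
\]
\end{enumerate}
Here the $C^{1/2}$ norm is the supremum norm plus the $\frac12$-H\"older seminorm for the parabolic distance.

\begin{proposition}\label{prop:reg}
For all $\delta,M>0$ there are $C_*,R,k_0$ such that, if \eqref{eq:she} is $k$-weak with $k\ge k_0$, then $Z$ is regular with probability at least $1-e^{-Mk}$.
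\end{proposition}

\begin{proof}
Work on the event of Proposition~\ref{prop:unit} with a small exponent $\delta'$. By (c), we have $U_t(B(y,1))\le C(1+|y|)^{\delta'}$ for all $y\in\R^2$, and likewise for $U^*_s$. With (a), this gives (R1).

Let $y\in\Z^2$ and $Y:=1+|y|$. The same upper bound shows that points outside $B(y,r)$ contribute at most $CY^{\delta'}e^{-r^2/8}$ to $P_{2-t}U_t(y)$. The lower bound in (c) then implies
\begin{equation}\label{eq:ball}
U_t(B(y,r))\ge\frac{Y^{-\delta'}}{2A}\qquad\text{for }r^2=C+16\delta'\log Y .
\end{equation}
The case $y=0$ determines $R$ and gives (R3).

Next,
\[
\frac{Z_{s,t}(x,1)}{U_s^*(x)}=\int g_{t-s}(x-y)\,e^{\Lambda(s,x,t,y)}\,U_t(\td y).
\]
Use (a), the upper bound on balls, and \eqref{eq:ball} at a lattice point nearest to $x$. This ratio and its reciprocal are then at most $C(1+|x|)^{C_2\delta'}$, with $C_2$ absolute. The same argument applies to $Z_{s,t}(1,y)/U_t(y)$. When $|x|\wedge|y|<1$ we have $\ip z\le3(1+|x-y|)$. So (a) gives (R2) once $(9+2C_2)\delta'\le\delta$.

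Finally, by Chapman--Kolmogorov, the function in (R4) is
\[
f(t,y)=\int\Gamma_x(t,y)\,Z_{s,0}(\varphi,x)U_0^*(x)\,\td x,\qquad\Gamma_x(t,y):=g_t(x-y)e^{\Lambda(0,x,t,y)} .
\]
By (a) and (b),
\[
\|\Gamma_x\|_{C^{1/2}([\tau,t_1]\times B)}\le Ce^{C|x|-|x|^2/2t_1},\qquad\inf_B\Gamma_x(t_2,\cdot)\ge C^{-1}e^{-C|x|-|x|^2/2t_2}.
\]
Since $1/t_1-1/t_2\ge t_2-t_1$, the quotient of these bounds is at most $e^{C_*/(t_2-t_1)}$ for every $x$. Integrating in $x$ proves (R4).
\end{proof}

A \emph{cell} is a triple $Q=(\rho,t_0,x_0)$ with $\rho\in2^{\Z}$, $t_0\in\tau\rho^2\Z$ and $x_0\in\rho\Z^2$. It is regular if the rescaled family
\[
\rho^2Z_{t_0+\rho^2s,\,t_0+\rho^2t}(x_0+\rho x,\,x_0+\rho y)\,\td x\,\td y
\]
is regular. The same rescaling is defined for any element of $\mathcal C$. For $\rho\ge\eps$, the rescaled equation is $k$-weak with $k=\log(\ell_c/\rho)$. Proposition~\ref{prop:reg} therefore gives
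\begin{equation}\label{eq:cell}
\PP(Q\text{ is not regular})\le(\rho/\ell_c)^M,\qquad\eps\le\rho\le e^{-k_0}\ell_c .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:she}]
Given $s,t,x,y$, choose $\rho\in2^\Z$ with $(t-s)/\rho^2\in[1/8,1/2)$, and $t_0$ with $0\le s-t_0<\tau\rho^2$. Choose $x_0$ nearest to whichever of $x,y$ has the smaller norm. If this cell is regular, (R2) gives \eqref{eq:gauss}. We have $\eps\le\rho\le\sqrt8\,r$, and at most $CN^3\rho^{-4}$ cells of size $\rho$ occur. Sum \eqref{eq:cell}, with $M+4$ in place of $M$, over these cells. If $r/\ell_c$ is too large for \eqref{eq:cell} to apply, the statement is trivial for large $C$.
\end{proof}

\section{Proofs for Theorems \ref{thm:gauss}--\ref{thm:sharp}}\label{sec:shf}

\subsection{Gaussian bounds}

\begin{lemma}\label{lem:closed}
The regular families form a closed subset of $\mathcal C$.
\end{lemma}

\begin{proof}
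Let $Z^n\to Z$ with every $Z^n$ regular. Condition (R1) bounds the masses of open sets from above, so it passes to the limit. It also gives uniform control of the tails, so both marginals of $Z^n_{s,t}$ converge vaguely for $0\le s\le t-\tau$, $t\le1$. Hence (R2) and (R3) pass to the limit.

Let $f_n$ be the functions in (R4). By (R3),
\begin{equation}\label{eq:inf}
\inf_Bf_n(t_2,\cdot)\le C_*Z^n_{s,t_2}\bigl(\varphi,\overline B(0,R)\bigr),
\end{equation}
which is bounded in $n$. By (R4) and the Arzel\`a--Ascoli theorem, a subsequence of $f_n$ converges uniformly on $[\tau,t_1]\times B$ for each $t_1<1$. Its limit satisfies (R4) for $Z$.
\end{proof}

By the portmanteau theorem, \eqref{eq:cell} holds for $\SZ$ and all small $\rho$, with the limiting value of $\ell_c$. Take $M=5$ and apply the Borel--Cantelli lemma. Almost surely,
\begin{equation}\label{eq:allreg}
\text{for each $N$, all small enough cells with $|t_0|,|x_0|\le N$ are regular for $\SZ$.}
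\end{equation}
The constants $C_*$ and $R$ do not depend on $\vartheta$. Theorem~\ref{thm:gauss} follows from \eqref{eq:allreg} by the choice of cells made in the proof of Theorem~\ref{thm:she}.\qed

\subsection{Doubling and Harnack inequality}

\begin{proof}[Proof of Theorem \ref{thm:harnack}]
Fix $\delta=1$. Assume \eqref{eq:allreg}, and assume that $\SZ_{s,t}(\R^2,\cdot)$ is locally finite for all rational $s<t$. The latter holds almost surely by the first moment. The rest of the proof is deterministic.

For a cell $Q$, write $U_t^Q:=\SZ_{t_0,t}(\R^2,\cdot)$ and $B_Q:=B(x_0,5R\rho)$, and define its \emph{core}
\[
Q^\circ:=[t_0+\rho^2/4,\ t_0+3\rho^2/4]\times B_Q .
\]
If $Q$ is regular, then (R1) and (R3) give
\begin{equation}\label{eq:ref}
C^{-1}\rho^2\le U_t^Q(\overline B(x_0,R\rho))\le U_t^Q(B_Q)\le C\rho^2,\qquad(t-t_0)/\rho^2\in[\tau,1].
\end{equation}

\medskip\noindent\textbf{Step 1: Positivity.}
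Let $s$ be rational, let $\varphi$ be an initial datum, and put $u_t:=\SZ_{s,t}(\varphi,\cdot)$. In every regular cell with $t_0\ge s$, property (R4) holds for $u$. Indeed, approximate $\varphi$ from below by compactly supported functions and use \eqref{eq:inf} at rational $t_2$. Let $f_Q$ be the resulting density of $u$ with respect to $U^Q$.

We claim that $u_t$ has full support for every $t>s$. By continuity of $\SZ$ at $(s,s)$, there is $t'\in(s,t)$ with $u_{t'}\ne0$. Suppose that $u$ charges $B_Q$ at some time in the core of a regular cell. By (R4) and \eqref{eq:ref}, it then charges $\overline B(x_0,R\rho)$ at every later time in the core, however close. This ball lies in $B_{Q'}$ for all cells $Q'$ of the same size whose center is within $\rho$ of $x_0$. For any $y$ and any small $\rho$, a finite chain of such cells between times $t'$ and $t$ shows that $u_t$ charges $\overline B(y,(R+1)\rho)$. This proves the claim. By (R4) with $t_1=1/8$, the function $f_Q$ is bounded away from zero on $Q^\circ$.

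\medskip\noindent\textbf{Step 2: Decay of oscillation.}
Now let $u=u^\varphi$. Let $\mathcal H_Q<\infty$ be the $\frac12$-H\"older seminorm of $\log f_Q$ on $Q^\circ$, computed in the rescaled coordinates of $Q$. For $(t,y)\in K$, let $Q_\rho$ be a cell of size $\rho$ with $x_0$ nearest to $y$ and $(t-t_0)/\rho^2\in[1/2,1/2+\tau)$. There is a dyadic $\rho_0>0$ such that all these cells with $\rho\le\rho_0$ are regular and have $t_0>0$.

Let $Q=Q_\rho$ and $Q'=Q_{\rho/2}$. The whole time interval of $Q'$ lies in that of $Q^\circ$, and
\[
\overline B(x_0,R\rho)\subset B_{Q'}\subset B_Q,
\]
where $x_0$ is the center of $Q$. By Step 1, $U^Q$ has a density $h$ with respect to $U^{Q'}$ that satisfies (R4) in the cell $Q'$. At the rescaled times $1/8$ and $7/8$ of $Q'$, \eqref{eq:ref} shows that $U^Q(B_{Q'})/U^{Q'}(B_{Q'})\in[C^{-1},C]$. In the coordinates of $Q'$, therefore,
\[
\sup_Bh(1/8,\cdot)\ge C^{-1},\qquad\inf_Bh(7/8,\cdot)\le C .
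\]
By (R4), on the core of $Q'$ we have $h\ge C^{-1}$ and $\|h\|_{C^{1/2}}\le C$, with a larger deterministic $C$. Since $U^{Q'}$ has full support, $f_{Q'}=f_Qh$ everywhere on that core. Consequently
\[
\mathcal H_{Q'}\le2^{-1/2}\mathcal H_Q+C .
\]
Only finitely many cells $Q_{\rho_0}$ arise as $(t,y)$ ranges over $K$. Iterating, we find $\rho_1>0$ and a deterministic $C$ such that
\begin{equation}\label{eq:flat}
\sup_{Q_\rho^\circ}f_{Q_\rho}\le C\inf_{Q_\rho^\circ}f_{Q_\rho}\qquad\text{for all }(t,y)\in K,\ \rho\le\rho_1 .
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.}
Let $r\le r_0:=\rho_1/8$. For (1), choose $\rho$ with $R+1<r/\rho\le2R+2$. Then
\[
\overline B(x_0,R\rho)\subset B(y,r)\subset B(y,2r)\subset B_{Q_\rho},
\]
and the claim follows from \eqref{eq:ref} and \eqref{eq:flat}.

For (2), let $f'_Q$ be the density associated with $\varphi'$. On the core of each regular cell with $t_0\ge0$ we have $w=f_Q'/f_Q$. These continuous functions agree on overlaps because $u$ has full support. Take $Q=Q_\rho$ with $4r\le\rho<8r$. Both cylinders in (2) lie in $Q^\circ$, and they are separated by a rescaled time of at least $1/32$. Apply (R4) to $f_Q'$ and \eqref{eq:flat} to $f_Q$.
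\end{proof}

\subsection{Sharpness}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Consider \eqref{eq:she} with $\eps$ small, $k:=\log\ell_c$ large and $u_0=g_1$. The mass $\ip{u_t,1}$ is a continuous martingale. By Lemma~\ref{lem:qv}, its quadratic variation at time $1$ lies in $[\frac1{4k},\frac1{2k}]$ outside an event of probability $e^{-ck}$.

For fixed $\kappa_0>0$ and large $k$, a Brownian motion stays above $\kappa_0$ throughout that time interval with probability at least $e^{-9\kappa_0^2k}$. To see this, require it to exceed $2\kappa_0$ at time $1/(4k)$. Choose $\kappa_0$ with $9\kappa_0^2\le(c\wedge1)/2$. The Dambis--Dubins--Schwarz theorem gives
\begin{equation}\label{eq:dev}
\PP\bigl(Z_{0,1}(g_1,1)\ge1+\kappa_0\bigr)\ge e^{-9\kappa_0^2k}-e^{-ck}\ge e^{-k}.
\end{equation}

The variable $Z_{0,1}(g_1,1)$ converges in law as $\eps\to0$, since the first moment controls the spatial tails. So \eqref{eq:dev} holds for $\SZ$ in the coordinates of a small cell of size $\rho$, with $e^{-k}=\rho/\ell_c$. The $\rho^{-2}$ cells $(\rho,i\rho^2,0)$, $0\le i<\rho^{-2}$, give independent events. By Borel--Cantelli and \eqref{eq:allreg}, for every small $\rho$ one of these cells is regular and its rescaled family $Z$ satisfies $Z_{0,1}(g_1,1)\ge1+\kappa_0$.

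Suppose that the inequality in the theorem were true in this cell. Integrating it over $x$, we would get
\[
(1-\kappa)\int_{|x|<1/\kappa}g_1(x-y)\,Z_{0,1}(\td x,\R^2)\le1
\]
for $U_1$-almost every $y\in B(0,1)$. The left side is continuous in $y$, and $U_1$ has full support by Step 1 above, so this holds at $y=0$. By (R1), the integral over $|x|\ge1/\kappa$ is at most $C\kappa$. Hence $Z_{0,1}(g_1,1)\le1+C\kappa$, a contradiction for small $\kappa$.
\end{proof}

\appendix

\section{The stability estimate}\label{app}

Throughout this appendix, $u$ solves a $k$-weak equation \eqref{eq:aux} with $\zeta\le\bar\zeta$, and $k$ is large. Constants depend only on $j$ and $\bar\zeta$. Put
\[
\eps_t:=\eps(1+\zeta t),\qquad V_t:=\beta^2j_{\eps_t}*j_{\eps_t},\qquad
\mathcal O_t:=\ip{u_t,V_t*u_t}=\beta^2\|j_{\eps_t}*u_t\|_{L^2}^2 .
\]
The quadratic variation of $\ip{u_t,1}$ is $\int_0^t\mathcal O_s\,\td s$.

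We use the Burkholder--Davis--Gundy (BDG) inequality with its optimal growth in $p$; see \cite{Sei10}. For $p\ge2$ and a Hilbert-valued stochastic integral $\mathcal M$ with scalar quadratic variation $\ip{\mathcal M}$, it reads
\[
\Bigl\|\sup_{t\le T}\|\mathcal M_t\|\Bigr\|_p\le C\sqrt p\,\bigl\|\ip{\mathcal M}_T^{1/2}\bigr\|_p .
\]

\subsection{Estimates on the overlap}

\begin{lemma}\label{lem:comm}
For $\eps\le1$, $f\in H^{3/2}$ and $w\in L^2$,
\[
\|j_\eps*(fw)-f\,(j_\eps*w)\|_{L^2}\le C\|f\|_{H^{3/2}}\|w\|_{H^{-1/2}} .
\]
\end{lemma}

\begin{proof}
Normalize both norms on the right to $1$. By Sobolev embedding, $\|f\|_{C^{1/2}}+\|\nabla f\|_{L^4}\le C$. Write $w=w_1+\nabla\cdot w_2$, with $w_1:=(1-\eps^2\Delta)^{-1}w$ and $w_2:=-\eps^2\nabla w_1$. Then $\|w_1\|_{L^2}\le C\eps^{-1/2}$ and $\|w_2\|_{L^2}\le C\eps^{1/2}$. After an integration by parts, the commutator at $x$ equals
\[
\int\bigl(f(y)-f(x)\bigr)\bigl(j_\eps(x-y)w_1(y)+\nabla j_\eps(x-y)\cdot w_2(y)\bigr)\td y-j_\eps*(\nabla f\cdot w_2)(x).
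\]
In the integral, $|f(y)-f(x)|\le C\eps^{1/2}$, so it is bounded in $L^2$. By Young's inequality, the last term has $L^2$ norm at most $\|j_\eps\|_{L^{4/3}}\|\nabla f\|_{L^4}\|w_2\|_{L^2}\le C$.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $S:=\sup_{t\le1}\|u_t\|_{H^{-1/2}}$. For $4\le p\le k$,
\[
\Bigl\|\int_0^1\mathcal O_t\,\td t\Bigr\|_{p/2}\le\frac Ck\|S\|_p^2 .
\]
\end{lemma}

\begin{proof}
If $\eps_1>1$, then $\eps_t\ge1/(1+\bar\zeta)$ and $\mathcal O_t\le C\beta^2S^2$, which suffices. Assume $\eps_1\le1$.

\medskip\noindent\textbf{Step 1: The kernel.}
Let $J:=j*j$. Since $\beta$ is small, a Neumann series solves
\[
\Phi=1+\frac{\beta^2}{2\pi}\log\frac1{|\cdot|}*(J\Phi)\quad\text{on }\overline B(0,1),
\]
with $\|\Phi-1\|_{C^1}\le C\beta^2$. Put $m:=\int J\Phi=1+O(\beta^2)$, $\nu:=J\Phi/m$ and $\nu_\eps:=\eps^{-2}\nu(\cdot/\eps)$. Fix a radial $\chi\in C_c^\infty$ equal to $1$ on $B(0,2)$. Then $\Delta(\chi\log\frac1{|\cdot|})=-2\pi\delta_0+\omega$ with $\omega\in C_c^\infty$. Define the even function
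\[
G_t:=\Bigl(\chi\log\frac1{|\cdot|}\Bigr)*\nu_{\eps_t}.
\]
For $|x|\le\eps_t$, the equation for $\Phi$ gives
\[
G_t(x)=\frac{2\pi}{\beta^2m}\Phi(x/\eps_t)-k_t,\qquad k_t:=\frac{2\pi}{\beta^2m}-\log\frac1{\eps_t}\ \ge\ k-C .
\]
Since $V_t$ is supported in this ball, $V_tG_t=2\pi\nu_{\eps_t}-k_tV_t$. We obtain the exact identity
\begin{equation}\label{eq:scatter}
(\Delta+V_t)G_t=-k_tV_t+\omega*\nu_{\eps_t}.
\end{equation}
The functions $\nu_{\eps_t}$ and $\partial_t\nu_{\eps_t}$ are bounded in $L^1$. Hence the Fourier transforms of $G_t$, $\partial_tG_t$ and $\omega*\nu_{\eps_t}$ are bounded by $C(1+|\xi|^2)^{-1}$.

\medskip\noindent\textbf{Step 2: The energy identity.}
Let $F_t:=\ip{u_t,G_t*u_t}$. By It\^o's formula and \eqref{eq:scatter},
\begin{equation}\label{eq:ito}
\int_0^1k_t\mathcal O_t\,\td t=F_0-F_1+\int_0^1\ip{u_t,(\omega*\nu_{\eps_t}+\partial_tG_t)*u_t}\,\td t+\mathcal M_1 .
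\end{equation}
Here $\mathcal M$ is a martingale with $\td\ip{\mathcal M}_t=4\beta^2\|j_{\eps_t}*(f_tu_t)\|_{L^2}^2\td t$, where $f_t:=G_t*u_t$. The other terms on the right are bounded by $CS^2$.

We have $\|f_t\|_{L^\infty}\le C\|f_t\|_{H^{3/2}}\le CS$. So Lemma~\ref{lem:comm} gives $\td\ip{\mathcal M}_t\le C(S^2\mathcal O_t+\beta^2S^4)\td t$. Set $q:=\|\int_0^1\mathcal O_t\,\td t\|_{p/2}<\infty$. By the BDG and Cauchy--Schwarz inequalities,
\begin{equation}\label{eq:mart}
\|\mathcal M_1\|_{p/2}\le C\sqrt p\,\bigl(\|S\|_p\sqrt q+\beta\|S\|_p^2\bigr).
\end{equation}
Since $p\le k\le2\pi/\beta^2$, \eqref{eq:ito} yields $kq\le C\|S\|_p^2+C\|S\|_p\sqrt{kq}$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
The letters $a,b$ range over $\{2^{-n}\colon n\ge0\}$, and $\mathcal I_a$ is the partition of $[0,1]$ into intervals of length $a$. For $h>0$ put $\|w\|_{(h)}:=\|(1-h\Delta)^{-1/4}w\|_{L^2}$. Comparing Fourier multipliers gives
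\begin{equation}\label{eq:LP}
\|w\|_{(b)}^2\le C\sum_{a\le b}(a/b)^{1/2}\|P_{2a}w\|_{L^2}^2,\qquad
\|w\|_{H^{-1/4}}^2\asymp\sum_aa^{1/4}\|P_{2a}w\|_{L^2}^2 .
\end{equation}
For random variables $(\xi_I)_{I\in\mathcal I_a}$, consider the norm $\mathcal N_a(\xi_I):=(\sum_I\E|\xi_I|^{p/2})^{2/p}$. For a process $w$, define
\begin{align*}
X_a(w)&:=\mathcal N_a\Bigl(\sup_{t\in I}\|P_{2a}w_t\|_{L^2}^2\Bigr),&\mathcal X(w)&:=\sum_aa^{1/4}X_a(w),\\
Y_a&:=\mathcal N_a\Bigl(\frac1a\int_I\mathcal O_t\,\td t+\frac1k\sup_{t\in I}\|u_t\|_{(a)}^2\Bigr),&\mathcal Y&:=\sum_aa^{1/4}Y_a .
\end{align*}
Since $2/p\le1/8$ and $\sup_{t\le1}\|u_t\|_{L^2}\in L^p$, we know a priori that $\mathcal X(u)<\infty$. Write $\bar u_t:=P_tu_0$ and $\tilde u:=u-\bar u$.

\medskip\noindent\textbf{Step 1: The overlap.}
Apply Lemma~\ref{lem:overlap} on $I\in\mathcal I_b$, conditionally on the past, after rescaling by $\sqrt b$ in (S1). The rescaled equation is still $k$-weak, with slope at most $\bar\zeta$. We get
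\[
\Bigl\|\frac1b\int_I\mathcal O_t\,\td t\Bigr\|_{p/2}\le\frac Ck\Bigl\|\sup_{t\in I}\|u_t\|_{(b)}^2\Bigr\|_{p/2}.
\]
A supremum over $I$ is at most the $\ell^{p/2}$ norm of the suprema over its subintervals. Hence \eqref{eq:LP} gives $Y_b\le Ck^{-1}\sum_{a\le b}(a/b)^{1/2}X_a(u)$, and so
\begin{equation}\label{eq:Y}
\mathcal Y\le Ck^{-1}\mathcal X(u).
\end{equation}

\medskip\noindent\textbf{Step 2: The stochastic convolution.}
Let $I=[t_0,t_0+a]\in\mathcal I_a$ and $T:=t_0+2a$. For $t\in I$ we have $\|P_{2a}\tilde u_t\|_{L^2}\le\|P_{T-t}\tilde u_t\|_{L^2}$. The process $P_{T-t}\tilde u_t$ is an $L^2$-valued martingale with quadratic variation
\[
\int_0^t\ip{u_s,(V_s\,g_{2(T-s)})*u_s}\,\td s .
\]
For $h>0$, the function $E:=V_s\,(g_{2h}-g_{2h}(0))$ satisfies $\|E\|_{L^1}+\sqrt h\|\nabla E\|_{L^1}\le C\beta^2/h$. This follows from $|g_{2h}(x)-g_{2h}(0)|\le Ch^{-1}(1\wedge|x|h^{-1/2})$ and $\int(V_s+|x||\nabla V_s|)\le C\beta^2$. Thus $|\widehat E(\xi)|\le C\beta^2h^{-1}(1+h|\xi|^2)^{-1/2}$, and
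\[
\ip{u_s,(V_sg_{2h})*u_s}\le\frac Ch\Bigl(\mathcal O_s+\frac1k\|u_s\|_{(h)}^2\Bigr).
\]
Split the time integral according to $T-s\in[b,2b]$, with $b\ge a$. Each piece is covered by a bounded number of intervals of $\mathcal I_b$, and each of these is used for at most $Cb/a$ choices of $I$. The BDG inequality gives $X_a(\tilde u)\le Cp\sum_{b\ge a}(b/a)^{2/p}Y_b$. Since $2/p\le1/8$,
\begin{equation}\label{eq:X}
\mathcal X(\tilde u)\le Cp\,\mathcal Y .
\end{equation}

\medskip\noindent\textbf{Step 3: Conclusion.}
Group the intervals $I$ according to $t_0+2a\in[2b,4b)$. This gives
\[
X_a(\bar u)\le C\sum_{b\ge a}(b/a)^{2/p}\|P_{2b}u_0\|_{L^2}^2 ,
\]
so $\mathcal X(\bar u)\le C\|u_0\|_{H^{-1/4}}^2$ by \eqref{eq:LP}. Combining this with \eqref{eq:Y} and \eqref{eq:X},
\[
\mathcal X(u)\le2\mathcal X(\bar u)+2\mathcal X(\tilde u)\le C\|u_0\|_{H^{-1/4}}^2+C\frac pk\mathcal X(u).
\]
For $p\le ck$ the last term can be absorbed. Therefore
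\[
\mathcal X(\tilde u)+p\,\mathcal Y\le C\frac pk\|u_0\|_{H^{-1/4}}^2 .
\]
By \eqref{eq:LP}, $\|\sup_{t\le1}\|\tilde u_t\|_{H^{-1/4}}\|_p^2\le C\mathcal X(\tilde u)$. By BDG, $\|\sup_{t\le1}|\ip{\tilde u_t,1}|\|_p^2\le CpY_1\le Cp\,\mathcal Y$. This proves the proposition.\qed

\subsection{The quadratic variation of the mass}
The following consequence of \eqref{eq:ito} was used for Theorem~\ref{thm:sharp}.

\begin{lemma}\label{lem:qv}
Let $\zeta=0$, $u_0=g_1$ and $k=\log\ell_c$. There is $c>0$ such that, for all small $\eps$ and large $k$,
\[
\PP\Bigl(k\int_0^1\mathcal O_t\,\td t\notin[1/4,1/2]\Bigr)\le e^{-ck}.
\]
\end{lemma}

\begin{proof}
Now $G_t$ does not depend on $t$, and $k_t=k+O(1)$. The quadratic forms on the right of \eqref{eq:ito} are bounded on $H^{-1/4}$. By Proposition~\ref{prop:stab}, Lemma~\ref{lem:overlap} and \eqref{eq:mart}, replacing $u_t$ by $g_{1+t}$ in these forms and dropping $\mathcal M_1$ causes an error of at most $C\sqrt{p/k}$ in $L^{p/2}$. Since $\Delta G=-2\pi\nu_\eps+\omega*\nu_\eps$, what remains is
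\[
2\pi\int_0^1\ip{g_{1+t},\nu_\eps*g_{1+t}}\,\td t=\tfrac12\log2+O(\eps).
\]
As $\frac12\log2\in(1/4,1/2)$, Markov's inequality with $p$ a small multiple of $k$ proves the claim.
\end{proof}

\end{document}
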